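# Fault Tolerant and Fully Dynamic DFS in Undirected Graphs: Near-Linear Time per Update

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm that maintains a depth first search (DFS) tree of an undirected graph under insertions and deletions of vertices and edges in $O(n\log^4 n)$ worst-case time per update, using linear space and linear preprocessing time. The previous best bound, $O(\sqrt{mn\log n})$, exceeds $n^{1.5}$ on dense graphs. The new bound is optimal up to a polylogarithmic factor. We also reduce the time for reporting a DFS tree after $k$ edge failures from $O(n(k+\log n)\log n)$ to expected $O(n\sqrt{k\log n}+n\log^2 n)$. For vertex failures, a polynomial improvement of this kind would refute the OMv conjecture.

## 1 Introduction

Depth first search underlies the classical linear time algorithms for biconnectivity, strong connectivity and many other graph problems, starting with the work of Tarjan [19]. On an undirected graph $G=(V,E)$ with $n$ vertices and $m$ edges, it produces a DFS tree in $O(m+n)$ time. When the graph changes slightly, one would like to obtain a new DFS tree without reading all the edges again.

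Two models capture this goal. In the *fault tolerant* model, $G$ is preprocessed once. A query specifies a set $F$ of failed vertices and edges, and asks for a DFS tree of $G\setminus F$. In the *fully dynamic* model, vertices and edges are inserted and deleted online, the changes accumulate, and a DFS tree is required after each of them. An inserted vertex may arrive with any set of incident edges.

### 1.1 Previous Results on Fault Tolerant and Dynamic DFS

Baswana and Khan [5] maintain a DFS tree under edge insertions in $O(n^2)$ total time. The first results allowing deletions in undirected graphs are due to Baswana, Chaudhury, Choudhary and Khan [3]. They handle $k$ failures in $O(nk\log^4 n)$ time, and fully dynamic updates in $O(\sqrt{mn}\log^{2.5}n)$ worst-case time. They also show that maintaining the tree explicitly requires $\Omega(n)$ time per update, and they give a conditional near-linear lower bound for vertex updates.

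Chen et al. [8] and Nakamura and Sadakane [16] improved the logarithmic factors in time and space. The best bounds known to us are those of Baswana, Gupta and Tulsyan [4]. After $O(m+n)$ preprocessing, they handle $k$ failures in $O(n(k'+\log n)\log n)$ time, where $k'\le k$ is the largest number of failures on a root-leaf path of the initial tree. This gives a fully dynamic update time of $O(\sqrt{mn\log n})$. They ask whether faster algorithms exist, particularly when only edges are updated.

Near-linear worst-case update time was known for insertions alone, where Chen et al. [9] achieve $O(n)$. In the parallel setting, Khan [12] obtains polylogarithmic update time with $m$ processors.

### 1.2 Familiarizing with the Problem

A rooted spanning forest of a graph is a *DFS forest* if every edge of the graph joins a vertex to one of its ancestors. An edge that violates this condition is a *cross edge*. We work with forests throughout. A dummy root adjacent to all vertices turns a DFS forest into a DFS tree.

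To see the difficulty, let a set $A$ of $k$ new vertices be joined arbitrarily to an independent set $I$. If each vertex of $A$ is treated separately, a traversal has about $nk$ pairs to inspect. A better description of the graph exists. A DFS threads $A$ onto long paths by borrowing at most $k$ vertices of $I$, and each remaining vertex of $I$ is then adjacent to only $O(\log n)$ of these paths.

Now suppose that $I$ is not independent, and that its vertices already lie on paths that we use to describe the rest of the graph. Each borrowed vertex cuts one of these paths. A single cut may create $\Theta(n)$ new pairs to inspect, and repairing it requires borrowing further vertices. A fast dynamic algorithm has to keep this cascade under control.

### 1.3 Overview of the Previous Results

The algorithm of [4] splits the initial DFS tree into paths such that each vertex has $O(\log n)$ paths above it. A new DFS then moves along whole subpaths at a time, and finds the relevant edges between a vertex and a subpath by searching sorted arrays. An update can add one more path above every vertex, so $k$ updates cost $\tilde O(nk)$. (The notation $\tilde O$ hides polylogarithmic factors.)

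In [3, 4, 8, 16], the only way to remove this accumulated cost is to rebuild the data structure from all $m$ edges. Doing so every $k$ updates costs $\tilde O(m/k+nk)$ per update, and the best choice of $k$ gives $\tilde O(\sqrt{mn})$.

### 1.4 Our Contribution

Our main result removes the dependence on $m$ from the update time. In the dynamic setting, $n$ and $m$ denote upper bounds on the numbers of vertices and edges present at any time.

**Theorem 1.1.** *There is a deterministic algorithm that maintains a DFS forest of an undirected graph explicitly, under any online sequence of vertex and edge insertions and deletions, in $O(n\log^4 n)$ worst-case time per update. It uses $O(m+n)$ space and preprocessing time.*

For the fault tolerant problem, we separate edge failures from vertex failures.

**Theorem 1.2.** *Given $G$ and $k\ge 1$, a randomized algorithm builds a data structure in $O(m+n)$ time and space with the following property. For any set $F$ of at most $k$ edges and $f$ vertices, chosen independently of the random bits, it reports a DFS forest of $G\setminus F$ in expected time*
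$$O\big(n\sqrt{k\log n}+n(f+\log n)\log n\big).$$
*The output is always correct. The same time bound holds deterministically, in the worst case, with $O((m+n)\sqrt{k\log n})$ space and preprocessing time.*

**Theorem 1.3.** *Assume the OMv conjecture, and fix $\gamma,\varepsilon\in(0,1]$. No data structure with polynomial preprocessing time reports a DFS forest after any set of at most $f=\lceil n^\gamma\rceil$ vertex failures in $O(nf^{1-\varepsilon})$ time.*

The main features of these results are as follows.

*Near-optimal update time:* Theorem 1.1 matches the $\Omega(n)$ lower bound of [3] up to a polylogarithmic factor. It improves on [4] whenever $m=\omega(n\log^7 n)$, and by a factor of about $\sqrt n$ on dense graphs. For sparser graphs, both bounds are $\tilde O(n)$.

*No cascade:* We keep $O(\log n)$ layers of paths. Layer $j$ is rebuilt every $2^j$ updates from layer $j+1$, without reading the whole graph. It hands down every path that has more than $n/2^j$ vertices below it. There are fewer than $2^j$ such paths, so the next layer can afford to process them again. The other paths suffer $O(2^j\log n)$ cuts, each creating at most $n/2^j$ new pairs. These cuts need no repair, so the losses of the layers add up instead of multiplying.

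*Edge failures are cheaper:* Theorem 1.2 answers the question of [4] for edge failures, and Theorem 1.3 shows that its dependence on $f$ is essentially necessary.

**Table 1.** Previous and new bounds, with $O(\cdot)$ omitted and $m\ge n$.

| | [3] | [8] | [16] | [4] | New |
|---|---|---|---|---|---|
| Space (words) | $m\log n$ | $m\log n$ | $m$ | $m$ | $m$ |
| Preprocessing | $m\log n$ | $m\log n$ | $m\sqrt{\log n}$ | $m$ | $m$ |
| $k$ edge failures | $nk\log^4 n$ | $nk\log^2 n$ | $nk\frac{\log^3 n}{\log\log n}$ | $n(k'+\log n)\log n$ | $n\sqrt{k\log n}+n\log^2n$ (expected) |
| Dynamic DFS | $\sqrt{mn}\log^{2.5}n$ | $\sqrt{mn}\log^{1.5}n$ | $\sqrt{mn}\frac{\log^{1.75}n}{\sqrt{\log\log n}}$ | $\sqrt{mn\log n}$ | $n\log^4 n$ |

Several ingredients come from earlier work. The traversal of Section 4 is a general form of the rerooting procedure of [4], and its path halving rule appears in [2, 3]. Joining paths through outside vertices is in the spirit of Aggarwal and Anderson [1]. Rebuilding in the background at geometrically spaced periods follows [6, 17]. The new elements of the dynamic algorithm are the rule that decides which paths are handed down, and the resulting bound on the cost of cuts.

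### 1.5 Organisation of the Paper

Section 2 collects notation and standard tools. Section 3 defines *guides*, our compact description of a graph, and Section 4 computes a DFS forest from a guide. Section 5 proves Theorems 1.2 and 1.3. Section 6 is the main part of the paper and proves Theorem 1.1; it does not depend on Section 5. The appendix gives applications.

## 2 Preliminaries

### 2.1 Notations

Graphs are simple, logarithms are to base 2, and the model is the word RAM with $\Theta(\log n)$-bit words. A path may consist of a single vertex.

- $T(v)$ is the set of descendants of $v$ in a rooted forest $T$, including $v$.
- A *downward path* of $T$ is a path in which each vertex is the parent of the next. Its first vertex is $top(P)$.
- For vertices $a,b$ on a common path and any vertex $w$, $near(w,a,b)$ is the neighbour of $w$ closest to $a$ on the subpath from $a$ to $b$. It is *null* if $w$ has no neighbour on that subpath.
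- An *index* for a family of vertex-disjoint paths in a graph is a data structure that answers all $near$ queries on these paths.

We store each path in an array, and each vertex stores its path and its position on it.

### 2.2 Heavy-Light Decomposition

We use a small variant of the decomposition of Sleator and Tarjan [18]. Let $T$ be a rooted forest on $n$ vertices, and let $R$ be a set of vertices that contains every vertex having a child. Each vertex with children in $R$ *picks* one such child $c$ with the largest $|T(c)|$. The picked edges partition $R$ into downward paths, called *heavy paths*. They can be found in $O(n)$ time.

**Lemma 2.1.**

(a) *A root-leaf path of $T$ contains at most $1+\log n$ tops of heavy paths. Hence $\sum_Q|T(top(Q))|\le n(1+\log n)$, the sum being over all heavy paths.*

(b) *For $\tau\ge1$, fewer than $n/\tau$ heavy paths $Q$ satisfy $|T(top(Q))|>\tau$.*

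*Proof.* A top that is not a root has a sibling whose subtree is at least as large. Its subtree is therefore at most half of its parent's, which gives (a).

For (b), call $v$ large if $|T(v)|>\tau$. Large vertices have children, so they lie in $R$. A vertex with a large child thus picks a large child. Consequently, on a heavy path with a large top, the last large vertex has no large child. The subtrees of these last vertices are disjoint, and each has more than $\tau$ vertices. ∎

### 2.3 Fractional Cascading

The following result of Chazelle and Guibas [7] is used only in Section 5. See also [4, Section 2.3].

**Lemma 2.2.** *Sorted arrays $A_1,\dots,A_n$ of total length $M$ can be preprocessed in $O(M+n)$ time and space so that, given $x,i,h$, the predecessor and successor of $x$ in each of $A_i,\dots,A_{i+h}$ can be located in $O(h+\log(M+2))$ total time.*

## 3 Guide Representation

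The shallow tree of [4] describes a graph by a hierarchy of paths. Our paths will come from several different forests, so we use a description that requires no hierarchy.

**Definition 3.1.** A *guide* for a graph $H$ consists of

- a partition $\mathcal P$ of the vertices into paths of $H$,
- a list $C(P)$ of vertices for each $P\in\mathcal P$, called the *clients* of $P$, and
- a list $E_0$ of edges of $H$, called *explicit* edges,

such that every edge of $H$ is explicit, or has one endpoint on some $P\in\mathcal P$ and the other in $C(P)$. The *weight* of the guide is $\Phi=\sum_{P}|C(P)|$.

A client of $P$ need not have a neighbour on $P$, and it may itself lie on $P$. As an example, take the heavy paths of a DFS forest $T$, with $C(P)=T(top(P))$ and $E_0=\emptyset$. By Lemma 2.1(a), this is a guide of weight $O(n\log n)$.

## 4 Guided DFS Traversal

We are given a guide for an $n$-vertex graph $H$, and access to $near(w,a,b)$ whenever $a,b$ lie on some $P\in\mathcal P$ and $w\in C(P)$.

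### 4.1 Visit Procedure

The unvisited vertices of a path $P$ always form a subpath, denoted $rest(P)$. On entering $rest(P)$, the traversal walks to its farther end. The subpath walked is called a *segment*. Each vertex $v$ has a list $A(v)$, which initially holds its neighbours in $E_0$. We call Visit on any desired root, and then on any unvisited vertex for as long as one exists.

```
Algorithm 1: Visit(x)
 1  P ← the path containing x
 2  y ← the end of rest(P) farther from x
 3  let s_1 = x, ..., s_h = y be the subpath from x to y
 4  mark s_1, ..., s_h visited; make each s_i the parent of s_{i+1}
 5  for each w in C(P):                                      // sweep
 6      z ← near(w, y, x); if z ≠ null, append w to A(z)
 7  for v = s_h down to s_1:
 8      for each u in A(v):
 9          if u is unvisited: parent(u) ← v; Visit(u)
10      for each P' with v in C(P'):
11          while rest(P') is nonempty:
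12              u ← near(v, the two ends of rest(P'))        // probe
13              if u = null: exit the while loop
14              parent(u) ← v; Visit(u)
15      v is finished
```

### 4.2 Time Complexity Analysis

A segment reduces $|rest(P)|$ from $r$ to at most $(r-1)/2$. So $P$ is divided into at most $\log(|P|+1)$ segments, each with one sweep.

For a fixed pair $(v,P')$, every probe except possibly the last starts a new segment of $P'$. Hence the pair is probed at most $1+\log(n+1)$ times, and there are at most $\Phi+n$ probes in total. The lists $A(v)$ have total length $O(|E_0|+\Phi\log n)$.

### 4.3 Correctness of Visit Procedure

Regard the visited but unfinished vertices as a stack. Line 4 pushes $s_1,\dots,s_h$ in this order, and line 15 pops $v$. Every non-root vertex is pushed as a child of the current top of the stack, along an edge of $H$.

We claim that each neighbour $u$ of $v$ is visited before $v$ is finished. By Definition 3.1 there are three cases.

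1. The edge is explicit. Then $u\in A(v)$, and lines 8–9 apply.
2. The vertex $u$ lies on $P'$ and $v\in C(P')$. When the while loop for $P'$ ends, $v$ has no neighbour in $rest(P')$.
3. The vertex $v$ lies on $P$ and $u\in C(P)$. The sweep of the segment containing $v$ puts $u$ in $A(z)$, where $z$ is $v$ or a later vertex of that segment. This list is scanned before $v$ is finished.

So for each edge, the endpoint pushed second is pushed while the other is still on the stack, and becomes its descendant. We have proved the following.

**Lemma 4.1.** *Algorithm 1 computes a DFS forest of $H$ in which each $P\in\mathcal P$ is divided into at most $\log(n+1)$ segments, each a downward path. It makes one sweep per segment and at most $\Phi+n$ probes, and it makes $O(\log n)$ queries for each pair of a path and a client. Apart from the queries, it uses $O(n+|E_0|+\Phi\log n)$ time and space.*

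## 5 Extension to Fault Tolerant DFS Tree

Write $F=F_V\cup F_E$ for the failed vertices and edges. A failed edge is expensive only if it belongs to the preprocessed forest. We therefore preprocess a forest that is unlikely to contain any given edge, at the price of some cross edges.

### 5.1 Starting from an Arbitrary Forest

Let $T$ be any rooted spanning forest of $G$, and let $B$ be its set of cross edges. Compute the heavy paths with $R=V$. Number the vertices in preorder, visiting picked children first, so that every heavy path and every set $T(v)$ is an interval. For each vertex, store the numbers of its neighbours in a sorted array. All arrays are filled by scanning the vertices in increasing order. Apply Lemma 2.2 to the arrays, taken in preorder of their owners. This takes $O(m+n)$ time.

Given $F$, let $k'$ be the largest number of failed vertices and edges on a root-leaf path of $T$. Remove the failures from the heavy paths, and let $\mathcal P$ be the resulting subpaths. Set $C(P)=T(top(P))\setminus F_V$, and let $E_0$ be the surviving edges of $B$. Every other surviving edge joins a vertex to a descendant, so this is a guide for $G\setminus F$.

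The top of a path in $\mathcal P$ is the top of a heavy path, or lies immediately below a failure. Hence
$$\Phi\le\sum_{P\in\mathcal P}|T(top(P))|\le n(1+\log n+k').$$

A probe is one binary search. A sweep on $P$ is one query of Lemma 2.2, and takes $O(|T(top(P))|+\log n)$ time. There are at most $n$ sweeps, and $O(\log n)$ for each path. So all probes and sweeps together take $O(n(k'+\log n)\log n)$ time.

It remains to keep queries from returning failed edges. Before the traversal, we mark the two array entries of each failed edge, using binary search. A query that lands on a marked entry steps along the array until it finds an unmarked entry or leaves the queried subpath. The entry for $x$ in the array of $w$ is stepped over only by queries of $w$ on the path containing $x$. By Lemma 4.1 there are $O(\log n)$ such queries. The marks also let us extract $E_0$ from $B$ in $O(|B|)$ time, and they are erased at the end. This gives the next lemma, whose case $B=\emptyset$ is essentially the fault tolerant algorithm of [4].

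**Lemma 5.1.** *After $O(m+n)$ preprocessing of $G$ and $T$, a DFS forest of $G\setminus F$ can be reported in $O(|B|+n(k'+\log n)\log n+|F_E|\log n)$ time.*

### 5.2 Choosing the Forest

If $k\log n>n^2$, a static DFS already meets the bound of Theorem 1.2. Otherwise $k\log n\le n\sqrt{k\log n}$. Let $\lambda$ be the smallest power of two that is at least $\sqrt{k\log n}$.

*Randomized choice.* Run a DFS on $G$ with one change. Whenever it is about to follow an edge to an unvisited vertex, toss a fresh coin. Follow the edge with probability $1/\lambda$, and otherwise discard it permanently. This way of exposing randomness is used in [13], and the count below is that of the sampling lemma in [11].

The resulting forest $T$ is a DFS forest of $G$ without the discarded edges. So every cross edge was discarded. Each edge receives at most one toss, whose outcome is independent of the event that the toss takes place. Therefore
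$$\Pr[e\in T]=\Pr[e\text{ receives a toss}]/\lambda\le 1/\lambda .$$
Since $T$ has fewer than $n$ edges, summing the equality over $e$ shows that the expected number of tosses is less than $\lambda n$. Thus $\mathbb E|B|<\lambda n$ and $\mathbb E[k']\le f+k/\lambda$.

*Deterministic choice.* Peel off forests as in sparse connectivity certificates [15]. For $i=1,\dots,\lambda$, let $T_i$ be a DFS forest of $G$ without the edges of $T_1,\dots,T_{i-1}$. Preprocess $G$ with each $T_i$ as in Lemma 5.1. The cross edges of $T_i$ lie in the earlier forests, so there are fewer than $\lambda n$ of them. The forests are edge-disjoint, so one of them contains at most $k/\lambda$ failed edges. We find it by storing with each edge the number of its forest. For this forest, $k'\le f+k/\lambda$.

In both cases, Lemma 5.1 gives time
$$O\big(\lambda n+n(f+k/\lambda+\log n)\log n+k\log n\big),$$
which proves Theorem 1.2. ∎

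If $k$ is not known in advance, we keep one structure for each power of two. This multiplies the space and preprocessing time by $O(\log n)$.

### 5.3 Vertex Failures

In the OMv problem, an $N\times N$ Boolean matrix $M$ is given, followed by $N$ vectors. Each Boolean product $Mv$ must be output before the next vector arrives. The *OMv conjecture* [10] states that for no $\delta>0$ can this be done in $O(N^{3-\delta})$ total time, even with error probability $1/3$. Our reduction follows the pattern of those in [10].

Suppose the data structure excluded by Theorem 1.3 exists, with preprocessing time $O(n^c)$ for some $c\ge1$. Put $p=\lceil N^{1/(2c)}\rceil$, $q=\lceil p^\gamma\rceil$ and $n=2p$. Split $M$ into $O(N^2/(pq))$ blocks with $p$ rows and $q$ columns, padding with zeros. View each block as a bipartite graph between its rows and columns, and add isolated vertices to reach $n$ vertices. Preprocessing all blocks takes $O(N^{2.5})$ time.

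Given $v$, in each block fail the columns on which $v$ is zero. A row of the block has product 1 with $v$ exactly when its vertex is not isolated in the reported forest. Each block takes $O(pq^{1-\varepsilon})$ time, so $Mv$ is found in $O(N^2/q^{\varepsilon})$ time. The total is $O(N^{2.5}+N^{3-\varepsilon\gamma/(2c)})$, contradicting the conjecture. This proves Theorem 1.3. ∎

## 6 Fully Dynamic DFS

We fix $V=\{1,\dots,n\}$ and represent absent vertices as isolated ones. Every update then changes only edges incident to a single vertex, which we call its *centre*. For an edge update, either endpoint serves. Let $G_t$ be the graph after $t$ updates. We use the following fact repeatedly: the adjacency of two vertices does not change while neither is a centre.

We may assume $m\le n^2/2$. If $m\le n\log^4n$, we run a static DFS after every update. Otherwise, let $L$ be the largest integer with $2^Ln\log^2n\le m$. Then
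$$2\le 2^L\le n\qquad\text{and}\qquad m=\Theta(2^Ln\log^2n).$$

Let $row_t(v)$ be the length-$n$ array marking the neighbours of $v$ in $G_t$. The *record* of update $s$ consists of its centre $c_s$ and the array $row_s(c_s)$.

**Lemma 6.1.** *Suppose we have the adjacency lists of $G_r$ and the records of updates $r+1,\dots,t$, where $t-r=O(2^L)$. Then any $row_t(v)$ can be computed in $O(n)$ time, and the adjacency lists of $G_t$ in $O(m)$ time.*

*Proof.* Let $s$ be the last of these updates with centre $v$, or let $s=r$ if there is none. Start from $row_s(v)$. For $i=s+1,\dots,t$, overwrite its entry $c_i$ with entry $v$ of $row_i(c_i)$. This yields $row_t(v)$.

To obtain $G_t$, keep the edges of $G_r$ that avoid all these centres, and add the edges given by the rows of the centres at time $t$. This takes $O(m+2^Ln)=O(m)$ time. ∎

### 6.1 Layers

**Definition 6.2.** A *layer* of level $j\in\{0,\dots,L\}$ and time $t$ consists of the following.

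- A set $X\subseteq V$ of *active* vertices.
- A DFS forest $T$ of the graph $H$ on $V$ whose edges are the edges of $G_t$ with an endpoint in $X$.
- The set $Y$ of *connectors*, the vertices outside $X$ that have a child in $T$.
- The heavy paths $\mathcal Q$ of $T$ with respect to $R=X\cup Y$.
- An index for $\mathcal Q$ in the whole graph $G_t$.

A path $Q\in\mathcal Q$ is *big* if $|T(top(Q))|>n/2^j$, and *small* otherwise.

At level $L$ we require $X=V$, and the layer also stores the adjacency lists of $G_t$. A layer of level $j<L$ has a *parent* layer of level $j+1$ and time $t'$, where $0\le t-t'<2^{j+2}$. Let $U$ be the set of centres of updates $t'+1,\dots,t$. We require
$$X=U\cup\{\text{vertices on the big paths of the parent}\}.\tag{1}$$

By Lemma 2.1(b), a layer of level $j$ has fewer than $2^j$ big paths. In particular, all paths at level 0 are small. A layer is never modified after it is built.

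### 6.2 Building a Layer

At level $L$, we run a static DFS on $G_t$ and concatenate the heavy paths into one order. The index consists of the adjacency lists sorted in this order. The construction takes $O(m)$ time, and a query is a binary search.

Now let $j<L$. Assume that the parent and its ancestors have been built, and that their indexes answer queries in $O(\log n)$ time. The ancestor at level $L$ has time greater than $t-2^{L+2}$. So Lemma 6.1 provides any row of $G_t$ in $O(n)$ time. The construction has three steps.

**Step 1: Cover $X$ by few paths.** Delete $U$ from the big paths of the parent, and add each vertex of $U$ as a one-vertex path. The resulting family $\mathcal X$ partitions $X$ into paths of $G_t$. Its size is
$$K\le 2^{j+1}+2|U|\le 10\cdot2^j .$$

For each $u\in U$, store $row_t(u)$. Also store, for each $x\in X$ and each direction along the path of $x$ in $\mathcal X$, the first neighbour of $u$ at or after $x$. This takes $O(n)$ time per vertex $u$. We can now answer $near(w,a,b)$ on $\mathcal X$ in $G_t$ as follows.

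- If $w\in U$, use the table of $w$.
- If $a=b\in U$, use the row of $a$.
- Otherwise neither $w$ nor any vertex of the subpath is in $U$. The answer is the same in $G_t$ as in $G_{t'}$, so ask the index of the parent.

**Step 2: Compute $T$.** Give every path of $\mathcal X$ the client list $V$. Make each vertex outside $X$ a one-vertex path without clients. With $E_0=\emptyset$, this is a guide for $H$ of weight $Kn$. Queries on $\mathcal X$ have the same answers in $H$ as in $G_t$. By Lemma 4.1, Algorithm 1 computes $T$ in $O(Kn\log^2n)$ time, and it divides $X$ into at most $K\log(n+1)$ segments.

In $H$, all neighbours of a connector lie in $X$. So a child of a connector is in $X$, and it is the first vertex of its segment. Distinct connectors have distinct children, and therefore
$$|Y|\le K\log(n+1).\tag{2}$$
Compute $\mathcal Q$, and store $row_t(y)$ for each $y\in Y$.

**Step 3: Build the index for $\mathcal Q$.** Counting each connector as a one-vertex segment, $R$ is divided into $s\le 2K\log(n+1)$ segments. A *run* is a maximal subpath of a path of $\mathcal Q$ that lies inside one segment.

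There are at most $2s$ runs. To see this, let $v$ be the first vertex of a run, and suppose that $v$ does not begin a segment. Then its parent lies in the same segment and has picked a child $c\ne v$. This child $c$ begins a segment, and it determines $v$. So at most $s$ runs are of this kind, and at most $s$ others begin a segment.

A query inside a run can be answered by Step 1, or from the row of a connector. For each vertex $w$, each run $\rho$ and each direction, we store the first neighbour of $w$ strictly beyond $\rho$ on the path of $\mathcal Q$ containing $\rho$. This entry is the first neighbour of $w$ in the next run if there is one, and is the entry of the next run otherwise. So each entry costs one query, and the table takes $O(ns\log n)=O(Kn\log^2n)$ time.

To answer $near(w,a,b)$ on $\mathcal Q$, query from $a$ to the end of its run in the direction of $b$. If the result is null, take the table entry for that run instead. Return the vertex found if it lies between $a$ and $b$, and return null otherwise.

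A query performs $O(1)$ work and makes at most one query to the parent. Unwinding the recursion up to level $L$ gives query time $O(L+\log n)=O(\log n)$, with a constant that does not depend on $j$. We summarize the construction.

**Lemma 6.3.** *A layer of level $j$ can be built in $O(2^jn\log^2n)$ time, and its index answers queries in $O(\log n)$ time. For $j<L$, it has $|U|+|Y|=O(2^j\log n)$ and uses $O(2^jn\log n)$ words, including working space. For $j=L$, it uses $O(m)$ words.*

### 6.3 From the Layers to a DFS Forest

Take a layer of level 0 and time $t$, together with its ancestors. We mark the objects of level $j$ with the subscript $j$, so the times are $t=t_0\ge t_1\ge\dots\ge t_L$. Let
$$W_j=U_0\cup\dots\cup U_{j-1}$$
be the set of centres of the updates after time $t_j$. Call a vertex *stale at level $j$* if it belongs to $R_i$ for some $i<j$. Every vertex of $W_j$ is stale at level $j$, because $U_i\subseteq X_i\subseteq R_i$.

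We form a guide for $G_t$. For each level $j$ and each **small** path $Q\in\mathcal Q_j$, let
$$C_Q=T_j(top(Q))\setminus W_j,$$
and do the following.

1. Delete from $Q$ the vertices that are stale at level $j$. Put each remaining maximal subpath in $\mathcal P$, with client list $C_Q$.
2. For each deleted vertex $x\notin W_j$ and each $w\in C_Q$, query $near(w,x,x)$ in the index of level $j$. If the answer is not null, put the edge $(w,x)$ in $E_0$.

**Lemma 6.4.** *This is a guide for $G_t$, and its queries can be answered in $O(\log n)$ time.*

*Proof.* The paths, clients and explicit edges contributed by level $j$ avoid $W_j$. On $V\setminus W_j$, the graphs $G_{t_j}$ and $G_t$ agree. So these paths and edges exist in $G_t$, and the index of level $j$ answers the queries of these clients correctly for $G_t$.

We next check that $\mathcal P$ partitions $V$. For a vertex $v$, let $j$ be the smallest level with $v\in R_j$. It exists because $R_L=V$. The path of $\mathcal Q_j$ through $v$ is small: this is automatic for $j=0$, and for $j>0$ a big path would put $v$ in $X_{j-1}$ by (1). So level $j$ places $v$ on a path of $\mathcal P$. At lower levels $v$ lies on no path, and at higher levels it is stale.

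Finally, let $e$ be an edge of $G_t$. Let $j$ be the smallest level such that $e$ has an endpoint in $X_j$. It exists because $X_L=V$. Neither endpoint lies in $U_i$ for any $i<j$, so neither lies in $W_j$. Hence $e$ is an edge of $G_{t_j}$, and thus of $H_j$.

Since $T_j$ is a DFS forest of $H_j$, we can write $e=(x,w)$ with $x$ a proper ancestor of $w$ in $T_j$. The vertex $x$ has a child, so it lies on some $Q\in\mathcal Q_j$. If $Q$ were big, then $j>0$ and $x\in X_{j-1}$, contrary to the choice of $j$. So $Q$ is small, and $w\in C_Q$. If $x$ is stale at level $j$, then $e\in E_0$. Otherwise $x$ lies on a path of $\mathcal P$ that has $w$ as a client. ∎

The next lemma shows that the cuts need no repair.

**Lemma 6.5.** *The guide satisfies $\Phi+|E_0|=O(n\log^2n)$, and it can be formed in $O(n\log^3n)$ time.*

*Proof.* Fix a level $j$. For a small path $Q\in\mathcal Q_j$, let $d(Q)$ be its number of stale vertices.

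Let $v$ be a stale vertex on such a path, and let $i<j$ be the largest level with $v\in R_i$. We claim that $v\in U_i\cup Y_i$. Otherwise, by (1), $v$ lies on a big path of level $i+1$. Then $v\in R_{i+1}$, so the choice of $i$ forces $i+1=j$. This is impossible, because the path through $v$ at level $j$ is small. By the claim and Lemma 6.3,
$$\sum_{Q\text{ small}}d(Q)\le\sum_{i<j}\big(|U_i|+|Y_i|\big)=O(2^j\log n).$$

The path $Q$ contributes at most $1+d(Q)$ paths to $\mathcal P$, and at most $d(Q)\,|C_Q|$ explicit edges. Since $Q$ is small, $|T_j(top(Q))|\le n/2^j$. Using Lemma 2.1(a), the contribution of level $j$ to $\Phi+|E_0|$ is at most
$$\sum_{Q\text{ small}}\big(1+2d(Q)\big)\,|T_j(top(Q))|\;\le\; n(1+\log n)+O(2^j\log n)\cdot\frac n{2^j}\;=\;O(n\log n).$$
There are $O(\log n)$ levels, which gives the first bound.

Membership in the sets $W_j$ and staleness at all levels can be tabulated in $O(nL)$ time. The displayed sum also bounds the work of listing the clients and the number of queries made in item 2. Each query takes $O(\log n)$ time, which gives the second bound. ∎

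Lemmas 4.1, 6.4 and 6.5 together give the following.

**Lemma 6.6.** *From a layer of level 0 and time $t$, and its ancestors, a DFS forest of $G_t$ can be computed in $O(n\log^4n)$ time and $O(n\log^3n)$ working space.*

### 6.4 Scheduling the Layers

For each level $j$, we build one layer for every time $t$ that is a multiple of $2^j$. The layers of time 0 are built during preprocessing, from level $L$ downwards, each with the preceding one as its parent. By Lemma 6.3 this takes $O(2^Ln\log^2n)=O(m)$ time.

For $t>0$, the construction of the layer of level $j$ and time $t$ is spread evenly over updates $t,\dots,t+2^j-1$. Its inputs are chosen as follows.

- For $j=L$, we obtain $G_t$ by Lemma 6.1 from the layer of level $L$ and time $t-2^L$. That layer was complete before update $t$.
- For $j<L$, the parent has time $t'$, the largest multiple of $2^{j+1}$ in $[0,\,t-2^{j+1}]$. If $t<2^{j+1}$, we take $t'=0$. The parent was complete before update $t$, and $t-t'<2^{j+2}$, as Definition 6.2 requires.

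Update $t$ is processed in three stages.

1. Compute $row_{t-1}(c_t)$ by Lemma 6.1 from the latest complete layer of level $L$. Apply the update to this row and store the record.
2. Advance the layer under construction at each level by $O(n\log^2n)$ steps. This completes the layer of level 0 and time $t$.
3. Output a DFS forest of $G_t$ by Lemma 6.6.

These stages take $O(n)$, $O(n\log^3n)$ and $O(n\log^4n)$ worst-case time, respectively.

It remains to bound the space. During update $t$, the layer under construction at level $i$ has time greater than $t-2^i$. Its ancestor at a level $j>i$ has time greater than
$$t-2^i-(2^{i+2}+\dots+2^{j+1})>t-2^{j+2}.$$
The latest complete layer of level $L$ also has time greater than $t-2^{L+2}$. So it suffices to keep the four most recent layers of each level and the last $2^{L+2}$ records. By Lemma 6.3 they occupy $O(m+2^Ln\log n)=O(m)$ words. The working space in Lemma 6.6 is also $O(m)$, since $m>n\log^4n$.

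This completes the proof of Theorem 1.1. ∎

The update time does not depend on the bound $m$. If no bound on the number of edges is known, one may take $m=n^2/2$, which affects only the space and the preprocessing time.

## 7 Conclusion

A DFS tree of an undirected graph can be maintained deterministically under arbitrary vertex and edge updates in $O(n\log^4n)$ worst-case time, with linear space and preprocessing. This determines the complexity of explicit maintenance up to a polylogarithmic factor. In the fault tolerant model, $k$ edge failures can be handled in $\tilde O(n\sqrt k)$ time. For vertex failures, the linear dependence on their number is essentially optimal under the OMv conjecture.

Two questions remain open. The first is whether the $O(n)$ update time known for insertions [9] can be attained when deletions are allowed. The second is whether $k$ edge failures can be handled in $\tilde O(n+k)$ time. Theorem 1.2 does not reach this bound, and we know of no lower bound that excludes it.

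## References

1. A. Aggarwal and R. J. Anderson. A random NC algorithm for depth first search. *Combinatorica*, 1988.
2. A. Aggarwal, R. J. Anderson and M.-Y. Kao. Parallel depth-first search in general directed graphs. *SIAM J. Comput.*, 1990.
3. S. Baswana, S. R. Chaudhury, K. Choudhary and S. Khan. Dynamic DFS in undirected graphs: breaking the $O(m)$ barrier. *SIAM J. Comput.*, 2019. arXiv:1502.02481.
4. S. Baswana, S. K. Gupta and A. Tulsyan. Fault tolerant and fully dynamic DFS in undirected graphs: simple yet efficient. *MFCS*, 2019. arXiv:1810.01726.
5. S. Baswana and S. Khan. Incremental algorithm for maintaining DFS tree for undirected graphs. *ICALP*, 2014.
6. J. L. Bentley and J. B. Saxe. Decomposable searching problems I: static-to-dynamic transformation. *J. Algorithms*, 1980.
7. B. Chazelle and L. J. Guibas. Fractional cascading I: a data structuring technique. *Algorithmica*, 1986.
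8. L. Chen, R. Duan, R. Wang and H. Zhang. Improved algorithms for maintaining DFS tree in undirected graphs. Preprint, 2016.
9. L. Chen, R. Duan, R. Wang, H. Zhang and T. Zhang. An improved algorithm for incremental DFS tree in undirected graphs. *SWAT*, 2018. arXiv:1607.04913.
10. M. Henzinger, S. Krinninger, D. Nanongkai and T. Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. *STOC*, 2015.
11. D. R. Karger, P. N. Klein and R. E. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. *J. ACM*, 1995.
12. S. Khan. Near optimal parallel algorithms for dynamic DFS in undirected graphs. *SPAA*, 2017. arXiv:1705.03637.
13. M. Krivelevich and B. Sudakov. The phase transition in random graphs: a simple proof. *Random Structures & Algorithms*, 2013.
14. S. Meierhans, M. Probst Gutenberg and Y.-C. Yeh. Dynamic connectivity, minimum spanning tree, and 2-edge connectivity with polylogarithmic worst-case update time. arXiv:2610.00491, 2026.
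15. H. Nagamochi and T. Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. *Algorithmica*, 1992.
16. K. Nakamura and K. Sadakane. A space-efficient algorithm for the dynamic DFS problem in undirected graphs. *WALCOM*, 2017.
17. M. H. Overmars and J. van Leeuwen. Worst-case optimal insertion and deletion methods for decomposable searching problems. *Inform. Process. Lett.*, 1981.
18. D. D. Sleator and R. E. Tarjan. A data structure for dynamic trees. *J. Comput. Syst. Sci.*, 1983.
19. R. E. Tarjan. Depth-first search and linear graph algorithms. *SIAM J. Comput.*, 1972.

## Appendix: Applications of Fully Dynamic DFS

The papers [3, 4] use dynamic DFS to answer connectivity, 2-edge connectivity and biconnectivity queries under vertex updates, with update time $\tilde O(\sqrt{mn})$. Our bound carries over to these problems. For the first two, a near-linear bound also follows by simulating a vertex update with edge updates in [14].

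Let $T^*$ be the forest computed in Lemma 6.6. Form a subgraph $G^*$ of $G_t$ from the edges of $T^*$ and the explicit edges. In addition, for each segment of each $P\in\mathcal P$ and each $w\in C(P)$, include the edges from $w$ to its first and last neighbours on that segment. The graph $G^*$ has $O(n\log^3n)$ edges and is found in $O(n\log^4n)$ time.

Consider a non-tree edge of $G_t$ that is not explicit. It has the form $(w,x)$, where $w\in C(P)$ and $x$ lies on a segment of $P$. This segment is a downward path of $T^*$.

- If $x$ is an ancestor of $w$, the first neighbour of $w$ on the segment is $x$ or an ancestor of $x$.
- If $x$ is a descendant of $w$, the last neighbour of $w$ on the segment is $x$ or a descendant of $x$.

In both cases, $G^*$ has a non-tree edge whose tree path contains the tree path of $(w,x)$. Hence the highest ancestor reached from any subtree by a non-tree edge is the same in $G^*$ as in $G_t$. These values and $T^*$ determine the bridges and the blocks [19], so we can compute them from $G^*$ in time linear in its size. Component labels and the rooted forest of blocks and cut vertices then answer each query in constant time.

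**Theorem A.1.** *Connectivity, 2-edge connectivity and biconnectivity queries on pairs of vertices can be answered in $O(1)$ time under vertex and edge insertions and deletions, with deterministic $O(n\log^4n)$ worst-case update time and $O(m+n)$ space and preprocessing time.*
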